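\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{$k$-Systems of Curves on Surfaces with Many Punctures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an oriented surface of genus $g$ with $n$ punctures, and fix $k\geq 2$. We prove that the maximum size of a family of pairwise non-homotopic essential simple closed curves on $S$ pairwise intersecting at most $k$ times is asymptotic to $n^{k+1}/(k+1)!$ if $k$ is even, and to $(2g+1)n^k/k!$ if $k$ is odd. This holds as $n\to\infty$ with $g$ fixed, and more generally whenever $g=o(n/\log n)$. The main tool is an analogue of the Sauer--Shelah lemma in which simple closed curves through punctures play the role of shattered sets.
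\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-system} of curves on a punctured surface $S$ is a set of pairwise non-homotopic essential simple closed curves, any two of which intersect at most $k$ times. We write $N(k,g,n)$ for the maximum size of a $k$-system on the oriented surface of genus $g$ with $n$ punctures. The first case is classical.

\begin{remark}
If $\chi(S)<0$, then a maximal $0$-system cuts $S$ into $2g-2+n$ pairs of pants. Of their $3(2g-2+n)$ ends, $n$ are punctures and the others are paired up by the curves, so $N(0,g,n)=3g-3+n$. Thus each new puncture is worth exactly one curve, whatever the genus.
\end{remark}

Juvan, Malni\v{c}, and Mohar proved that $N(k,g,n)$ is always finite \cite{JMM}, and Farb and Leininger later popularized the problem of estimating it. For $k=1$, Malestein, Rivin, and Theran gave a quadratic lower bound and an exponential upper bound in the genus, and showed that a puncture is worth on the order of $g$ curves \cite{MRT}. Przytycki obtained polynomial upper bounds for all $k$ from his theorem that the largest $k$-systems of \emph{arcs} have size of order $|\chi|^{k+1}$ \cite{P}. Greene then proved that
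\begin{equation}\label{greene}
N(k,g,0)=O_k(g^{k+1}\log g)\qquad (g\geq2)
\end{equation}
\cite{G}, and Aougab and Gaster removed the logarithm for $k=1$ \cite{AG}. Since punctures can be traded for handles, \eqref{greene} gives $N(k,g,n)=O(n^{k+1}\log n)$ for fixed $k$ and $g$. The dependence on $n$ was studied directly by Aougab, Biringer, and Gaster.

\begin{theorem}[{\cite[Theorem~1.2]{ABG}}]
There is a constant $C=C(k)$ such that $N(k,g,n)\leq N(k,g,0)+C(g+n)^{2k+2}$. For $k=2$, the exponent may be lowered to $3$.
\end{theorem}

For even $k$, they also give a lower bound of about $n^{k+1}/(k+1)^{k+1}$. Sharp results have mostly concerned arcs, and only small $k$. Przytycki settled the case $k=1$ \cite{P}, and the case $k=2$ was treated on spheres and discs by Smith and Przytycki \cite{SP}, Bar-Natan \cite{BN}, and Douba \cite{D}. In particular, Douba showed that the largest $2$-systems of arcs joining two given punctures of an $n$-punctured sphere have size $\binom n3$. Our main result determines the leading term in $n$ for the original problem about curves, for every $k\geq 2$ and every genus.

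\begin{theorem}\label{main}
For each $k\geq2$ there is a constant $C=C(k)$ such that the following holds for all $g\geq0$ and $n\geq3$. If $k$ is even, then
\[
\binom{n-1}{k+1}\leq N(k,g,n)\leq\binom n{k+1}+N(k,g,0)+C(g+1)(g+n)^k.
\]
If $k$ is odd, then
\[
(2g+1)\binom{n-1}{k}\leq N(k,g,n)\leq(2g+1)\binom nk+N(k,g,0)+C(g+1)^2(g+n)^{k-1}.
\]
\end{theorem}

\begin{corollary}\label{asymptotics}
Fix $k\geq2$. If $n\to\infty$ and $g=o(n/\log n)$, then
\[
N(k,g,n)\sim
\begin{cases}
\dfrac{n^{k+1}}{(k+1)!}&\text{if $k$ is even},\\[2.5ex]
(2g+1)\dfrac{n^k}{k!}&\text{if $k$ is odd}.
\end{cases}
\]
\end{corollary}

So for even $k$ the genus has no effect on the leading term, and allowing one more intersection multiplies that term by exactly $2g+1$. For even $k$, the condition on $g$ can be relaxed at most to $g=o(n)$, since cutting along $g$ disjoint curves shows that $N(k,g,n)\geq N(k,0,n+2g)$. We do not determine the leading term when $g$ is comparable to $n$ or larger. In particular, we do not determine it for closed surfaces.

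\subsection*{Organization}
Section~\ref{definitions} contains definitions, and in Section~\ref{example} we construct $k$-systems that give the lower bounds.

For the upper bounds we forget punctures one at a time, as in \cite{MRT,ABG,BN,D}. In the case $k=2$, Douba enlarges a system so that the arcs lost by forgetting a puncture $r$ are counted by paths through $r$ \cite[Sections~4 and~7]{D}. We show that such an enlargement is possible for every $k$, and that the procedure can be applied again to the curves through $r$. This leads us to \emph{necklaces}, that is, simple closed curves that pass through some of the punctures. Pushing a necklace off each of its punctures, to either side, gives its \emph{resolutions}. Let $H_j=H_j(k,g)$ be the supremum of the sizes of families of necklaces that pass through all the punctures of the $j$-punctured surface of genus $g$, and whose essential resolutions together form a $k$-system. In Section~\ref{fibers} we prove the following analogue of the lemma of Sauer \cite{Sa} and Shelah \cite{Sh}.

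\begin{theorem}\label{sauer}
For all $k,g,n$, we have $N(k,g,n)\leq\sum_{j=0}^n\binom njH_j$.
\end{theorem}

In Section~\ref{top}, we find the largest $j$ for which $H_j$ can be nonzero, and bound $H_j$ there by $1$ or $2g+1$, according to the parity of $k$. The remaining terms are controlled by the next lemma, which is proved in Section~\ref{proofoflemma}.

\begin{lemma}\label{lower}
For each $k\geq2$ there is a constant $C=C(k)$ such that $H_j\leq C(g+1)^{k+1-j}$ for all $g\geq0$ and $1\leq j\leq k$.
\end{lemma}

We deduce Theorem~\ref{main} and Corollary~\ref{asymptotics} in Section~\ref{final}.

\section{Definitions}\label{definitions}

\subsection{Curves and arcs}
Let $\Sigma$ be a closed, connected, oriented surface of genus $g$, let $P\subset\Sigma$ be a finite set of \emph{punctures}, and let $S=\Sigma-P$. All curves and isotopies are piecewise smooth, and isotopies fix $P$ pointwise. To \emph{forget} a puncture $r$ is to replace $P$ by $P-\{r\}$.

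A \emph{curve} is a simple closed curve in $S$. It is \emph{inessential} if it bounds a disc in $\Sigma$ containing at most one puncture, and \emph{essential} otherwise. An \emph{arc} is a properly embedded open interval in $S$. It is \emph{essential} if it cannot be properly homotoped into a puncture. Homotopic essential curves or arcs are isotopic \cite[Section~1.2]{FM}. We write $i(\cdot,\cdot)$ for the geometric intersection number. A \emph{$k$-system} of curves, or of arcs, is a set of isotopy classes of essential curves, or arcs, with pairwise intersection numbers at most $k$.

Let $X$ be a finite union of pairwise disjoint arcs and curves, and let $\beta$ be a curve transverse to $X$. An \emph{empty bigon} between $\beta$ and $X$ is a closed disc in $S$ whose boundary consists of a segment of $\beta$ and a segment of $X$. We use the following two results.

\begin{lemma}[{The bigon criterion \cite[Proposition~1.7 and Section~1.2.7]{FM}}]\label{bigon}
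The curve $\beta$ minimizes $|\beta\cap X|$ in its isotopy class if and only if it forms no empty bigon with $X$.
\end{lemma}

\begin{theorem}[{\cite[Theorem~1.5]{P}}]\label{przytycki}
For each $m\geq0$ there is a constant $C=C(m)$ such that every $m$-system of arcs on an oriented punctured surface of Euler characteristic $\chi<0$ has size at most $C|\chi|^{m+1}$.
\end{theorem}

\subsection{Necklaces}
Let $T\subset P$. A \emph{$T$-necklace} is a simple closed curve $\gamma$ in $\Sigma$ with $\gamma\cap P=T$. Necklaces are unoriented, and we do not distinguish between isotopic necklaces. The components of $\gamma-T$ are the \emph{edges} of $\gamma$. If $T\neq\emptyset$, the edges are $|T|$ arcs. An $\emptyset$-necklace is just a curve, which may be inessential. For a curve $\beta$, we let $i(\gamma,\beta)$ be the minimum of $|\gamma\cap\beta'|$ over curves $\beta'$ isotopic to $\beta$. Note that
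\begin{equation}\label{inessential}
i(\gamma,\beta)\leq2\quad\text{if $\beta$ is inessential.}
\end{equation}

For $r\in T$, we can push $\gamma$ slightly off $r$ to either side. This gives two $(T-\{r\})$-necklaces, the \emph{$r$-resolutions} of $\gamma$. A \emph{resolution} of $\gamma$ is a curve obtained by doing this at every point of $T$.

A \emph{$k$-family} of $T$-necklaces is a set of $T$-necklaces whose essential resolutions together form a $k$-system. With $k$ and $g$ fixed, let $F(n,j)$ be the supremum of the sizes of $k$-families of $T$-necklaces when $|P|=n$ and $|T|=j$. Then
\[
N(k,g,n)\leq F(n,0)\qquad\text{and}\qquad H_j=F(j,j).
\]

\section{A $k$-system of asymptotically maximum size}\label{example}

Let $k\geq2$ and $n\geq3$, and let $d$ be the largest even integer with $d\leq k$. As in the examples of Bar-Natan \cite{BN} and Douba \cite{D}, we use graphs of polynomials.

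Choose $n-2$ points $(x_t,y_t)\in\mathbb R^2$ with distinct $x_t$. For $a\in\{0,\ldots,2g\}$, let $V_a$ be the $(d+1)$-dimensional affine space of polynomials $ax^{d+1}+q(x)$ with $\deg q\leq d$. The equations $f(x_t)=y_t$ define $n-2$ hyperplanes in $V_a$. By interpolation, any $d+1$ or fewer of them meet transversally, and if the $y_t$ are generic then no $d+2$ of them have a common point. The hyperplanes therefore cut $V_a$ into
\[
R=\sum_{s=0}^{d+1}\binom{n-2}{s}\geq\binom{n-1}{d+1}+2
\]
regions. Choose one polynomial from each region, and call the resulting set $\mathcal F_a$.

Take $L$ larger than every $|x_t|$ and than the absolute value of every root of a difference of two chosen polynomials. Let $Q$ be a tall rectangle over $[-L,L]$ containing the points $(x_t,y_t)$ and the graphs of the chosen polynomials over $[-L,L]$. Since $d+1$ is odd, the endpoints of the graphs from $\mathcal F_0,\ldots,\mathcal F_{2g}$ occur in that order from bottom to top on the right side of $Q$, and from top to bottom on the left side. Choose disjoint intervals $J_a^+$ on the right side and $J_a^-$ on the left side containing the endpoints belonging to $\mathcal F_a$. For each $a$, attach a band joining $J_a^+$ to $J_a^-$, upper end to upper end. The bands are attached in the pattern of the opposite sides of a $(4g+2)$-gon, so we obtain an oriented surface of genus $g$ with two boundary components. We cap these with once-punctured discs and puncture $Q$ at the points $(x_t,y_t)$. This is our surface $S$.

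For $f\in\mathcal F_a$, let $\gamma_f$ be the graph of $f$, closed up by a straight segment in the $a$th band. Consider two distinct chosen polynomials $f\in\mathcal F_a$ and $f'\in\mathcal F_{a'}$.

If $a=a'$, then $f-f'$ changes sign at most $d$ times, and the two curves cross in the band exactly when the number of sign changes is odd. Since $d$ is even, $i(\gamma_f,\gamma_{f'})\leq d$. In $H_1(S;\mathbb Z/2)$, the curves differ by the sum of the loops around those $(x_t,y_t)$ that lie between the two graphs. These points form a nonempty proper subset of the punctures, so the curves are not homotopic.

If $a\neq a'$, then $f-f'$ has degree $d+1$, and the curves cross an odd number of times, at most $d+1$. Again they are not homotopic.

If $g\geq1$, the last paragraph also shows that every $\gamma_f$ is nonseparating, hence essential. If $g=0$, every $\gamma_f$ separates the two capping punctures, so at most two of the $\gamma_f$ are inessential, and we discard those. For even $k=d$, we keep only the curves coming from $\mathcal F_0$. For odd $k=d+1$, we keep the curves coming from all the $\mathcal F_a$. We obtain a $k$-system of size at least $\binom{n-1}{k+1}$ in the first case, and at least $(2g+1)\binom{n-1}k$ in the second.

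\section{Properties of $r$-isotopic necklaces}\label{fibers}

Fix $T\subset P$ and $r\in P-T$. Two $T$-necklaces are \emph{$r$-isotopic} if they become isotopic when $r$ is forgotten. They are \emph{$r$-adjacent} if they are the two $r$-resolutions of some $(T\cup\{r\})$-necklace. Kent, Leininger, and Schleimer showed that a class of $r$-isotopic curves is naturally the vertex set of a tree \cite{KLS}. We do not use their result, but it explains the main point of this section, Lemma~\ref{path}, which says that intersection numbers are quasiconvex along such a tree.

Let $\eta$ be a $(T\cup\{r\})$-necklace with $r$-resolutions $\gamma$ and $\gamma'$, and let $e$ be the union of $r$ and the edges of $\eta$ ending at $r$. Thicken $e$ to a region $B\subset S\cup\{r\}$ that misses the other edges of $\eta$. If $T\neq\emptyset$, then $B$ is a strip whose ends converge to points of $T$. If $T=\emptyset$, then $B$ is an annulus. In both cases $B$ has two sides $a$ and $a'$, and we may take $\gamma$ and $\gamma'$ to be the results of replacing $e$ by $a$ and by $a'$. We call $B$ a \emph{corridor} from $\gamma$ to $\gamma'$.

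A \emph{finger} is an embedded path in $B$ from $r$ to $a$ that meets $\partial B$ only at its endpoint. Removing a neighbourhood of a finger from $B$ leaves an unpunctured strip or annulus. Consequently, dragging $\gamma$ along any finger until it reaches $r$ gives $\eta$, and dragging it past $r$ gives $\gamma'$.

\begin{lemma}\label{corridor}
Let $B$ be a corridor from $\gamma$ to $\gamma'$ with sides $a\subset\gamma$ and $a'\subset\gamma'$. Let $\beta\not\subset B$ be a curve that is transverse to $\gamma\cup a'$ and forms no empty bigon with it.
\begin{enumerate}[label=(\roman*)]
\item If $i(\gamma',\beta)\leq i(\gamma,\beta)$, then some finger is disjoint from $\beta$.
\item If $i(\gamma',\beta)<i(\gamma,\beta)$, then a segment of $\beta$ and a segment of $a$ bound a disc in $B$ containing $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each component of $\beta\cap B$ is a segment with endpoints on $a\cup a'$. Let $m$ be the number of components with both endpoints on $a$, and let $m'$ be the number with both endpoints on $a'$. Each of these components cuts off a disc from $B$, and this disc contains $r$ because there are no empty bigons. A disc cut off along $a$ is disjoint from a disc cut off along $a'$, so $m=0$ or $m'=0$. By Lemma~\ref{bigon},
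\[
i(\gamma,\beta)-i(\gamma',\beta)=|a\cap\beta|-|a'\cap\beta|=2(m-m').
\]
This proves (ii), and shows that $m'=0$ under the hypothesis of (i). If $m>0$, we find the required finger in the innermost disc cut off along $a$. If $m=0$, then every component of $\beta\cap B$ runs from $a$ to $a'$, so every component of $B-\beta$ meets $a$, including the one containing $r$.
\end{proof}

\begin{lemma}\label{maximum}
If $\gamma,\gamma'$ are the $r$-resolutions of $\eta$, and $\beta$ is an essential curve, then
\[
i(\eta,\beta)=\max\{i(\gamma,\beta),i(\gamma',\beta)\}.
\]
\end{lemma}

\begin{proof}
We can resolve $\eta$ inside a disc around $r$ that misses $\beta$, so the left side is at least the right side. For the converse, assume that $i(\gamma',\beta)\leq i(\gamma,\beta)$. Choose a corridor $B$, and isotope $\beta$ to form no empty bigon with $\gamma\cup a'$. If $\beta\subset B$, then, since $\beta$ is essential, $B$ is an annulus and $\beta$ is isotopic to one of its sides. In this case $i(\eta,\beta)=0$. Otherwise, drag $\gamma$ to $r$ along the finger given by Lemma~\ref{corridor}(i). The result is a representative of $\eta$ that meets $\beta$ in $i(\gamma,\beta)$ points.
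\end{proof}

Applying Lemma~\ref{maximum} at each point of $T$, and recalling \eqref{inessential}, we obtain the following.

\begin{corollary}\label{resolutions}
If $\gamma$ is a necklace and $\beta$ is an essential curve, then $i(\gamma,\beta)$ is the maximum of $i(\alpha,\beta)$ over the resolutions $\alpha$ of $\gamma$. In particular, if $k\geq2$ and $\gamma,\delta$ belong to a common $k$-family, then $i(\gamma,\beta)\leq k$ for every resolution $\beta$ of $\delta$.
\end{corollary}

\begin{lemma}\label{convex}
Let $\gamma_-$ and $\gamma_+$ be distinct $T$-necklaces, both $r$-adjacent to $\gamma$, and let $\beta$ be a curve. If $i(\gamma_-,\beta)<i(\gamma,\beta)$, then $i(\gamma_+,\beta)>i(\gamma,\beta)$.
\end{lemma}

\begin{proof}
Fix representatives of $\gamma$ and $\beta$ that form no empty bigon. Choose corridors $B_\pm$ from $\gamma$ to $\gamma_\pm$, with sides $a_\pm\subset\gamma$ and $a'_\pm$. Since $i(\gamma,\beta)>0$, the curve $\beta$ is contained in neither corridor.

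We may assume that $a'_\pm$ forms no empty bigon with $\beta$. Indeed, suppose that $E$ is an innermost such bigon. If $\gamma$ met $E$, it would have to enter and leave $E$ through $\beta$, and so would form an empty bigon with $\beta$. Thus $E$ misses $\gamma$, and we can push $a'_\pm$ across $E$ by an isotopy fixing $\gamma$. This decreases $|a'_\pm\cap\beta|$.

By Lemma~\ref{corridor}(ii), there is a disc $D\subset B_-$ that contains $r$ and is bounded by a segment of $\beta$ and a segment of $a_-$. Suppose that $i(\gamma_+,\beta)\leq i(\gamma,\beta)$. By Lemma~\ref{corridor}(i), $B_+$ contains a finger $f$ disjoint from $\beta$. This finger starts in $D$ and meets $\gamma\cup\beta$ only at its endpoint, so it stays in $D$ and ends on $a_-$. Hence $f$ is also a finger of $B_-$. Dragging $\gamma$ along $f$ past $r$ now gives both $\gamma_+$ and $\gamma_-$, a contradiction.
\end{proof}

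\begin{lemma}\label{path}
If $\gamma$ and $\gamma'$ are $r$-isotopic $T$-necklaces, then there are $T$-necklaces $\gamma=\gamma_0,\gamma_1,\ldots,\gamma_\ell=\gamma'$, with consecutive ones $r$-adjacent, such that
\[
i(\gamma_s,\beta)\leq\max\{i(\gamma,\beta),i(\gamma',\beta)\}
\]
for all $s$ and all curves $\beta$.
\end{lemma}

\begin{proof}
Let $h_t$ be an isotopy of $\Sigma$ that fixes $P-\{r\}$ and carries $\gamma$ to $\gamma'$. After a perturbation, the path $t\mapsto h_t^{-1}(r)$ crosses $\gamma$ transversally and finitely many times. Between these times, $h_t(\gamma)$ is a $T$-necklace whose isotopy class does not change. At each such time, $h_t(\gamma)$ is a $(T\cup\{r\})$-necklace whose $r$-resolutions are the $T$-necklaces just before and just after. So $\gamma$ and $\gamma'$ are joined by a sequence in which consecutive necklaces are $r$-adjacent.

Take a shortest such sequence, so that its terms are distinct. Given $\beta$, let $s$ be the first index at which $i(\gamma_s,\beta)$ attains its maximum. If $0<s<\ell$, then $i(\gamma_{s-1},\beta)<i(\gamma_s,\beta)$ and $i(\gamma_{s+1},\beta)\leq i(\gamma_s,\beta)$, which contradicts Lemma~\ref{convex}.
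\end{proof}

\begin{proof}[Proof of Theorem~\ref{sauer}]
We first show that
\begin{equation}\label{recursion}
F(n,j)\leq F(n-1,j)+F(n,j+1)\qquad\text{for }0\leq j<n.
\end{equation}
Let $|P|=n$ and $|T|=j$, pick $r\in P-T$, and let $\mathcal N$ be a $k$-family of $T$-necklaces. Extend the set of its essential resolutions to a $k$-system $\Gamma$ that is maximal under inclusion. For $U\subset P$, let $\Gamma_U$ be the set of $U$-necklaces $\gamma$ such that $i(\gamma,\beta)\leq k$ for all $\beta\in\Gamma$. By Corollary~\ref{resolutions} and the maximality of $\Gamma$, a $U$-necklace lies in $\Gamma_U$ if and only if all its essential resolutions lie in $\Gamma$. Thus $\Gamma_U$ is a $k$-family, and $\mathcal N\subset\Gamma_T$.

Form a graph with vertex set $\Gamma_T$ and with one edge for each $\eta\in\Gamma_{T\cup\{r\}}$, joining the two $r$-resolutions of $\eta$. This graph has at most $F(n,j+1)$ edges. Suppose that $\gamma,\gamma'\in\Gamma_T$ are $r$-isotopic. Then the necklaces $\gamma_s$ of Lemma~\ref{path} all lie in $\Gamma_T$. By Lemma~\ref{maximum}, a $(T\cup\{r\})$-necklace with $r$-resolutions $\gamma_s$ and $\gamma_{s+1}$ lies in $\Gamma_{T\cup\{r\}}$. So $\gamma$ and $\gamma'$ are in the same component of the graph.

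Forgetting $r$ does not increase intersection numbers, and it keeps inessential curves inessential. It therefore maps $\Gamma_T$ onto a $k$-family on the surface with $n-1$ punctures. It follows that the graph has at most $F(n-1,j)$ components. The number of vertices of a graph is at most the number of its components plus the number of its edges, so \eqref{recursion} holds.

By induction on $n-j$, inequality \eqref{recursion} and Pascal's rule give
\[
F(n,j)\leq\sum_{s=0}^{n-j}\binom{n-j}{s}H_{j+s}.
\]
The case $j=0$ is the theorem.
\end{proof}

\section{Necklaces through every puncture}\label{top}

In this section and the next, we take $T=P$ and write $j=|P|$. Our aim is to find resolutions that intersect a given necklace many times.

\begin{lemma}\label{self}
If $j\geq2$, then every $P$-necklace $\gamma$ has a resolution $\beta$ with $i(\gamma,\beta)=2\lfloor j/2\rfloor$.
\end{lemma}

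\begin{proof}
Orient $\gamma$ and push it off its punctures alternately to the left and to the right. If $j$ is odd, the first and last punctures receive the same side. The resulting curve can be drawn to cross $2\lfloor j/2\rfloor$ edges once each and to miss any remaining edge. It forms no bigon with $\gamma$, since it meets no edge twice.
\end{proof}

We call a $P$-necklace \emph{nondegenerate} if its edges are essential and pairwise non-isotopic arcs. This is automatic if $j\geq3$. Suppose that $j\geq1$ and $\chi(S)<0$, and fix a complete hyperbolic metric of finite area on $S$. We represent each nondegenerate necklace by the union of $P$ and the geodesics isotopic to its edges.

Let $\gamma$ and $\delta$ be distinct nondegenerate $P$-necklaces. Call an edge \emph{common} if it belongs to both of them. A common edge is disjoint from all other edges of $\gamma$ and $\delta$. The remaining edges cross transversally, and we let $x(\gamma,\delta)$ be the number of their crossings in $S$. The points of $P$ and the common edges form a proper subgraph of the cycle $\gamma$. Its components are therefore paths, possibly single points, and we call them \emph{chains}.

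Around each puncture $z$, choose a disc $D_z$ that is bounded by a horocycle and that the edges meet only in radii. For a chain $K$ with $v(K)$ vertices, let $U_K$ be the disc formed by the $D_z$ with $z\in K$ together with thin strips along the edges of $K$. Each of $\gamma$ and $\delta$ meets $\partial U_K$ in two points, and these four points are distinct. We define $c(K)$ to be the element of $\{v(K),v(K)+1\}$ that is odd if these two pairs of points are linked on $\partial U_K$, and even otherwise. If we reroute $\gamma$ and $\delta$ inside $U_K$ so that they are transverse there, then the number of their crossings in $U_K$ has the parity of $c(K)$.

\begin{lemma}\label{distance}
If $\gamma$ and $\delta$ are distinct nondegenerate $P$-necklaces, then $\delta$ has a resolution $\beta$ with
\[
i(\gamma,\beta)=x(\gamma,\delta)+\sum_Kc(K)\geq j,
\]
where the sum is over all chains.
\end{lemma}

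\begin{proof}
We let $\beta$ agree with $\delta$ outside the discs $U_K$. Inside $U_K$, we let $\beta$ pass the vertices of $K$ alternately on the left and on the right of $\delta$, crossing each edge of $K$ once. There are two ways to do this. Exactly two ends of non-common edges of $\gamma$ lie in $U_K$, and each of them is crossed, inside the corresponding disc $D_z$, for exactly one of the two choices. So the numbers of crossings in $U_K$ for the two choices are each at least $v(K)-1$, have sum $2v(K)$, and have the parity of $c(K)$. One of them therefore equals $c(K)$, and we make that choice. Now $|\gamma\cap\beta|=x(\gamma,\delta)+\sum_Kc(K)$, which is at least $\sum_Kv(K)=j$.

It remains to show that $\beta$ forms no empty bigon with $\gamma$. Otherwise, take an innermost one, and let $\tau\subset\beta$ be its side. Then $\tau$ joins two points of a single edge $a$ of $\gamma$ and does not meet $\gamma$ elsewhere. The edge $a$ is not common, since $\beta$ meets each common edge only once. As $\beta$ crosses $\gamma$ along every common edge and inside every $U_K$, there are just two possibilities.

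The first is that $\tau$ lies in a single disc $D_z$ and joins the two ends of $a$. Lifting the bigon to the hyperbolic plane, we find a lift of $a$ whose two ideal endpoints coincide, which is impossible.

The second is that $\tau$ runs along a single non-common edge $b$ of $\delta$, and each endpoint of $\tau$ either is a point of $a\cap b$ or lies in the disc $D_z$ at an end of $b$. Lifting the bigon gives distinct geodesics $\tilde a$ and $\tilde b$. An endpoint of the first kind gives a point of $\tilde a\cap\tilde b$, and an endpoint of the second kind gives a common ideal endpoint of $\tilde a$ and $\tilde b$. Thus $\tilde a$ and $\tilde b$ have two common points in the closed disc, which is again impossible.
\end{proof}

\begin{corollary}\label{toplevel}
Let $k\geq2$.
\begin{enumerate}[label=(\roman*)]
\item If $k$ is even, then $H_{k+1}\leq1$, and $H_j=0$ for $j\geq k+2$.
\item If $k$ is odd, then $H_k\leq2g+1$, and $H_j=0$ for $j\geq k+1$.
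\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{self} and Corollary~\ref{resolutions}, we have $H_j=0$ whenever $2\lfloor j/2\rfloor>k$. This gives both vanishing statements. In the two remaining cases $j\geq3$, so $\chi(S)<0$ and all necklaces are nondegenerate. Let $\gamma,\delta$ be distinct members of a $k$-family, and let $\beta$ be the resolution of $\delta$ from Lemma~\ref{distance}. By Corollary~\ref{resolutions},
\[
j\leq i(\gamma,\beta)\leq k.
\]
If $j=k+1$, this is impossible, which proves (i).

If $j=k$ is odd, then $i(\gamma,\beta)$ is odd. Since $\beta$ is homotopic to $\delta$ in $\Sigma$, the classes of $\gamma$ and $\delta$ in $H_1(\Sigma;\mathbb Z/2)$ have intersection number $1$. We conclude by the rank argument of \cite{MRT}. The mod $2$ intersection matrix of $m$ members of the family has zeros on the diagonal and ones elsewhere, so its rank is at least $m-1$. Its rank is also at most $2g$, so $m\leq2g+1$.
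\end{proof}

\section{Proof of Lemma~\ref{lower}}\label{proofoflemma}

The idea is to replace all punctures but one by rows of $M$ punctures. Each necklace then gives rise to roughly $M^{j-1}$ arcs, and we will see that Theorem~\ref{przytycki} applies to all these arcs together.

\begin{proof}[Proof of Lemma~\ref{lower}]
Let $1\leq j\leq k$, and let $\mathcal N$ be a finite $k$-family of $P$-necklaces with $|P|=j$. If $g=0$ and $j\leq2$, there is only one $P$-necklace. We may thus assume that $\chi(S)<0$.

\step{Step 0. We may assume that the members of $\mathcal N$ are nondegenerate.}
If $j=1$, there is only one degenerate necklace, the boundary of a disc. If $j=2$, then $g\geq1$, and a degenerate necklace consists of two parallel copies of an arc $e$ joining the two punctures. It is determined by $e$. Let $e,e'$ be the arcs of two degenerate members of $\mathcal N$. One resolution $\beta$ of the second necklace bounds a disc neighbourhood of $e'$. By Corollary~\ref{resolutions}, we can isotope $e$ to meet $\beta$ at most $k/2$ times. Then at most $k/4$ components of the intersection of $e$ with the disc have both endpoints on $\beta$. Within the disc, $e'$ can be isotoped to meet each of these components at most once and to miss the rest of $e$. Hence $i(e,e')\leq\lfloor k/4\rfloor\leq k-2$. By Theorem~\ref{przytycki}, there are $O_k((g+1)^{k-1})$ degenerate members of $\mathcal N$, which is within the desired bound for $j=2$. This completes Step~0.

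\medskip
Represent the members of $\mathcal N$ by geodesics, and choose the discs $D_z$ so that all their edges meet each $D_z$ only in radii. Fix $z_0\in P$ and set $M=g+1$. For each $z\neq z_0$, identify $D_z$ with a round disc of radius $M+1$ centered at $z$, and choose a radius $\rho_z$ that lies in no edge. Add $M$ new punctures on $\rho_z$, at distances $1,\ldots,M$ from $z$. We call the part of $\rho_z$ from $z$ to the last new puncture the \emph{row} at $z$. The punctures divide each row into $M$ arcs, which we call \emph{gaps}. Let $S'$ be the resulting surface, so that $|\chi(S')|=2g-2+j+(j-1)M$.

Let $\gamma\in\mathcal N$ and $\mathbf t=(t_z)\in\{1,\ldots,M\}^{P-\{z_0\}}$. For each $z\neq z_0$, remove the part of $\gamma$ within distance $t_z-\frac12$ of $z$. Replace it by the arc of the circle of radius $t_z-\frac12$ that has the same endpoints and crosses $\rho_z$. We obtain an arc $\gamma_{\mathbf t}$ on $S'$ with both ends at $z_0$. It meets the row at $z$ exactly once, in the $t_z$th gap.

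\step{Step 1. The arcs $\gamma_{\mathbf t}$ are essential and pairwise non-homotopic.}
For $j=1$ there are no rows, and this is clear. For $j\geq2$, the mod $2$ intersection numbers of $\gamma_{\mathbf t}$ with the gaps show that $\gamma_{\mathbf t}$ is essential, and they determine $\mathbf t$. Suppose that $\gamma_{\mathbf t}$ is homotopic to $\delta_{\mathbf t}$, and choose lifts of these arcs with the same ends in the universal cover of $S'$. Each lift meets each lift of a gap at most once, so it crosses exactly those lifts of gaps that separate its ends. The two lifts thus cross the same lifts of gaps in the same order. Their corresponding pieces lie in the same complementary region of the lifted gaps, and each such region is simply connected. Collapsing each row to a point, we see that the edges of $\gamma$ are homotopic in $S$ to the edges of $\delta$. Hence $\gamma=\delta$.

\step{Step 2. Any two arcs $\gamma_{\mathbf t},\delta_{\mathbf u}$ can be drawn with at most $k-1$ crossings.}
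If $t_z=u_z$, enlarge one of the two circular arcs in $D_z$ slightly. Then in each $D_z$ with $z\neq z_0$, one of our two arcs has the larger radius. We call it \emph{outer} at $z$, and the other one \emph{inner} at $z$.

Along each common edge of $\gamma$ and $\delta$, draw the two strands side by side. At an end $z\neq z_0$ of the edge, place the outer strand on the side toward which it turns, so that it turns away without crossing the inner strand. The strands need to exchange sides at most once along the edge. If one end of the edge is $z_0$, they need not exchange sides at all, since we are free to choose their order at $z_0$. There are no crossings in $D_{z_0}$. For $z\neq z_0$, the only crossings in $D_z$ are between the outer circular arc and those radial segments of the inner arc that lie on non-common edges, with at most one crossing on each such segment.

If $\gamma=\delta$, then all edges are common, so there are at most $\max\{j-2,0\}\leq k-1$ crossings.

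Now let $\gamma\neq\delta$, and consider a chain $K$. If $z_0\notin K$, then $U_K$ contains at most $v(K)-1$ crossings along common edges, and at most two others. The number of crossings in $U_K$ has the parity of $c(K)$ and is at most $v(K)+1$, so it is at most $c(K)$.

If $z_0\in K$, consider either side of $z_0$ in $K$, and suppose that it has $v'$ vertices. If $v'=0$, it contributes no crossings. If $v'\geq1$, it contributes at most $v'-1$ crossings along common edges and at most one in the disc around its last vertex. So $U_K$ contains at most $v(K)-1\leq c(K)-1$ crossings.

The total number of crossings is therefore at most $x(\gamma,\delta)+\sum_Kc(K)-1$. By Lemma~\ref{distance} and Corollary~\ref{resolutions}, this is at most $k-1$.

\step{Step 3. $|\mathcal N|=O_k((g+1)^{k+1-j})$.}
By Steps~1 and~2, the arcs $\gamma_{\mathbf t}$ form a $(k-1)$-system of size $|\mathcal N|M^{j-1}$ on $S'$. Since $M=g+1$, we have $|\chi(S')|=O_k(g+1)$. Theorem~\ref{przytycki} now gives $|\mathcal N|(g+1)^{j-1}=O_k((g+1)^k)$. As $\mathcal N$ was an arbitrary finite $k$-family, the lemma follows.
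\end{proof}

\section{Proof of Theorem~\ref{main}}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
The lower bounds were established in Section~\ref{example}. For the upper bounds, we apply Theorem~\ref{sauer}. A closed surface has just one isotopy class of inessential curves, so $H_0=N(k,g,0)+1$.

If $k$ is even, then Corollary~\ref{toplevel}(i) and Lemma~\ref{lower} give
\[
N(k,g,n)\leq\binom n{k+1}+N(k,g,0)+1+C\sum_{j=1}^{k}\binom nj(g+1)^{k+1-j}.
\]
Each term of the sum is at most $(g+1)(g+n)^k$.

If $k$ is odd, then Corollary~\ref{toplevel}(ii) and Lemma~\ref{lower} give
\[
N(k,g,n)\leq(2g+1)\binom nk+N(k,g,0)+1+C\sum_{j=1}^{k-1}\binom nj(g+1)^{k+1-j}.
\]
Each term of the sum is at most $(g+1)^2(g+n)^{k-1}$. In both cases, the theorem follows after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{asymptotics}]
By \eqref{greene}, together with the finiteness of $N(k,g,0)$ for $g\leq1$ \cite{JMM}, we have $N(k,g,0)=O_k((g+1)^{k+1}\log(g+2))$. If $g=o(n/\log n)$, this is $o((g+1)n^k)$, and hence also $o(n^{k+1})$. The last term of each upper bound in Theorem~\ref{main} is smaller than the first by a factor of $O_k((g+1)/n)$. The upper and lower bounds are therefore asymptotic to one another.
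\end{proof}

\end{document}
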